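# Finitely presented groups with no d-Σ₂ Scott sentence, and a finitely presented group isomorphic to its direct square

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit finitely presented group with solvable word problem that has no d-$\Sigma_2$ Scott sentence. For every c.e. set $W$ we also construct a finitely presented Hopfian group with solvable word problem that has an $X$-computable d-$\Sigma_2$ Scott sentence exactly when $X$ computes $W$. These results answer questions of Knight–Saraph, Ho, Harrison-Trainor–Ho and Paolini. Related constructions settle two older problems: there is a nontrivial finitely presented group $G\cong G\times G$, and there are finite polyhedra that homotopy dominate each other without being homotopy equivalent.

## 1. Introduction

A *Scott sentence* for a countable structure is a sentence of $\mathcal L_{\omega_1\omega}$ that characterizes it among countable structures. A sentence is *d-$\Sigma_2$* if it is the conjunction of a $\Sigma_2$ and a $\Pi_2$ sentence. The *index set* of a structure is the set of indices of its computable copies. A finitely generated group is computable exactly when its word problem is solvable.

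### Previous results

Knight and Saraph [KS] showed that every computable finitely generated group has a computable $\Sigma_3$ Scott sentence. Ho [Ho] improved this to d-$\Sigma_2$ for polycyclic groups and several other solvable groups. Paolini [Pa] did the same for hyperbolic and polycyclic-by-finite groups.

In the other direction, Harrison-Trainor and Ho [HH] built a computable finitely generated group with no d-$\Sigma_2$ Scott sentence. There is also one that has a d-$\Sigma_2$ Scott sentence but no computable one (see [HT] and [Pa, §1]). Neither construction gives a finitely presented group. Three questions remained.

1. Does every finitely presented group with solvable word problem have a d-$\Sigma_2$ Scott sentence? This is asked in [HH]; see also [Pa, Question 1.1]. Knight and Saraph conjectured that it even has a computable one [KS, Conjecture 2].
2. If such a group has a d-$\Sigma_2$ Scott sentence, must it have a computable one? [Pa, Question 1.2]
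3. For finitely generated groups, does the complexity of the index set always match that of an optimal computable Scott sentence? [Ho, §1.1]

A counterexample to the first question must be isomorphic to a proper retract of itself. Whether any finitely presented group has that property is itself a long-standing problem [Pa, Ko].

### New results

We answer all three questions negatively. Write $H\preceq_1G$ if the subgroup $H$ is *existentially closed* in $G$. This means that every finite system of equations and inequations over $H$ that is solvable in $G$ is solvable in $H$.

**Theorem A.** *Let $G$ have generators $a_1,t_1,a_2,t_2,u,x,y$ and relations*

$$
\begin{gathered}
t_1a_1t_1^{-1}=a_1^2,\qquad t_2a_2t_2^{-1}=a_2^2,\qquad uxu^{-1}=y,\qquad uyu^{-1}=xy,\\
[a_1,a_2]=[a_1,t_2]=[t_1,a_2]=[t_1,t_2]=[u,a_1a_2]=[u,t_1t_2]=1,\\
[x,a_2]=[x,t_2]=[y,a_1]=[y,t_1]=[x,y]=[x,a_1]=x^5=1 .
\end{gathered}
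$$

*Then $G$ has solvable word problem and is isomorphic to a proper existentially closed retract of itself. It has no d-$\Sigma_2$ Scott sentence, and its index set is $m$-complete $\Sigma^0_3$.*

**Theorem B.** *For every c.e. set $W$ there is a finitely presented Hopfian group $G_W$ with solvable word problem in which the automorphism orbit of a generating tuple is Turing equivalent to $W$. The group $G_W$ has an $X$-computable d-$\Sigma_2$ Scott sentence if and only if $W\le_TX$.*

*If $W$ is low and noncomputable, then the index set of $G_W$ is d-$\Sigma^0_2$, although $G_W$ has no computable d-$\Sigma_2$ Scott sentence.*

Theorem B also proves Paolini's conjecture on the weak Whitehead problem [Pa, Conjecture 1.7].

A well-known problem, usually attributed to Hirshon, asks whether a nontrivial finitely presented group can be isomorphic to its direct square [BMS, Problem FP2]. Finitely generated examples were found by Tyrer Jones [TJ] and Meier [Me], and one with property (T) appears in [PT]. Baumslag and Miller [BM] found a nontrivial finitely presented group that maps onto its square. We solve the problem.

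**Theorem C.** *Every finitely presented group embeds in a finitely presented group $G$ such that $G\cong G\times G$ and $G$ has no d-$\Sigma_2$ Scott sentence.*

Borsuk asked in 1967 whether two compact ANRs that homotopy dominate each other must be homotopy equivalent [Bo, Ch. IX, Problem 12.7]. The answer is positive for polycyclic-by-finite fundamental groups and for various 2-complexes; see [Ko, KKR]. The module behind Theorem A shows that it is negative in general.

**Theorem D.**

1. *There are infinitely many pairwise non-isomorphic finitely presented groups with solvable word problem, each isomorphic to an existentially closed retract of every other. They satisfy the same $\Sigma_2$ sentences. So no d-$\Sigma_2$ sentence characterizes any of them even among finitely presented groups.*
2. *There are infinitely many pairwise homotopy inequivalent finite 5-dimensional polyhedra, each of which homotopy dominates every other.*

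The main idea is to find a finitely presented module $N$ with $N\cong N\oplus P$ and $P\neq0$, and then to make a semidirect product $N\rtimes Q$ finitely presented without losing this isomorphism.

**Conventions.** Throughout, $k=\mathbb F_5$. Rings are associative and unital, and modules are left modules. We write ${}^gh=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$.

## 2. Two criteria

A finitely generated group $G$ is *self-reflective* if it has a proper subgroup $H\cong G$ with $H\preceq_1G$.

**Fact 2.1** [HH]. A finitely generated group has no d-$\Sigma_2$ Scott sentence if and only if it is self-reflective. The index set of a computable self-reflective group is $m$-complete $\Sigma^0_3$.

**Fact 2.2** [AKM, relativized]. A computable group generated by a finite tuple $\bar g$ has an $X$-computable d-$\Sigma_2$ Scott sentence if and only if the orbit of $\bar g$ is defined by an $X$-computable $\Pi_1$ formula.

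**Lemma 2.3.** *Let $N$ and $P$ be modules over a group $Q$. If $N$ contains a copy of $P^n$ for every $n$, then $N\rtimes Q$ is an existentially closed retract of $(N\oplus P)\rtimes Q$. In particular, if $N\cong N\oplus P$ with $P\ne0$ and $N\rtimes Q$ is finitely generated, then $N\rtimes Q$ is self-reflective.*

*Proof.* Choose embeddings $f_1,\dots,f_n\colon P\to N$ with independent images. The maps
$$r_i(v,p,q)=(v+f_i(p),q)$$
are retractions onto $N\rtimes Q$. If $r_i$ and $r_j$ both kill $(v,p,q)$ and $i\neq j$, then $q=1$ and $f_i(p)=-v=f_j(p)$, so $p=0$ and $v=0$. Thus each nontrivial element is killed by at most one $r_i$.

Now take a solution of a system over $N\rtimes Q$ with fewer than $n$ inequations. Every $r_i$ preserves the equations, and some $r_i$ preserves all the inequations. This gives a solution in $N\rtimes Q$. The last assertion follows because $N\cong N\oplus P^n$ for all $n$. ∎

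The next lemma is the relativization of [Pa, Theorem 1.4]. We include Paolini's argument.

**Lemma 2.4.** *Let $G=\langle\bar g\rangle$ be a finitely presented Hopfian group with solvable word problem, and let $O$ be the orbit of $\bar g$. Then $G$ has an $X$-computable d-$\Sigma_2$ Scott sentence if and only if $O\le_TX$.*

*Proof.* Let $\theta(\bar x)$ be the conjunction of the defining relations. Since $G$ is Hopfian, $O$ is the set of generating tuples that satisfy $\theta$, so $O$ is c.e. An $X$-computable $\Pi_1$ definition makes its complement $X$-c.e., and then $O\le_TX$.

Conversely, if $O\le_TX$, the following $\Pi_1$ formula is $X$-computable, where $\bar w$ ranges over tuples of words:
$$\bigwedge_{\bar w(\bar g)\notin O}\forall\bar y\ \neg\big(\theta(\bar y)\wedge\bar x=\bar w(\bar y)\big).$$
A tuple outside $O$ fails it, with $\bar y=\bar g$. If $\theta(\bar y)$ holds and $\bar g=\bar w(\bar y)$, then the endomorphism $\alpha\colon\bar g\mapsto\bar y$ is onto, hence an automorphism, and $\bar w(\bar g)=\alpha^{-1}(\bar g)\in O$. So $\bar g$ satisfies the formula, which therefore defines $O$. Apply Fact 2.2. ∎

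## 3. Proof of Theorem A

### From modules to finitely presented groups

Let $\pi$ be a finitely presented group with finite generating set $S$. Define the finitely presented group
$$D(\pi)=\big\langle\,\pi\times\pi,\ u\ \big|\ [u,(s,s)]=1\ \ (s\in S)\,\big\rangle .$$
For a $\mathbb Z\pi$-module $M$, let $\widehat M$ be $M\oplus M$ with the $D(\pi)$-action
$$(g,h)\cdot(v,w)=(gv,hw),\qquad u\cdot(v,w)=(w,v+w).$$
The functor $M\mapsto\widehat M$ preserves direct sums. The proof of the next lemma is in the spirit of Baumslag's finitely presented metabelian group [Ba].

**Lemma 3.1.** *If $M$ is a finitely presented $\mathbb Z\pi$-module, then $\widehat M\rtimes D(\pi)$ is finitely presented. If $\pi$ and $M$ have solvable word problem, so does this group.*

*Proof.* First let $M$ be free of rank $r$. Form a finitely presented group $E$ from $D(\pi)$ by adding generators $x_i,y_i$ for $1\le i\le r$ and, for all $i,j$ and all $s\in S$, the relations
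$$[x_i,(1,s)]=[y_i,(s,1)]=[x_i,y_j]=1,\qquad {}^ux_i=y_i,\qquad {}^uy_i=x_iy_i .$$
The conjugate ${}^{(g,h)}x_i$ depends only on $g$; call it $x_i(g)$. Similarly put $y_i(h)={}^{(g,h)}y_i$. Conjugating $[x_i,y_j]=1$ by $(g,h)$ gives
$$[x_i(g),y_j(h)]=1\qquad\text{for all }g,h\in\pi. \tag{1}$$
Since $u$ commutes with $(g,g)$, we also have
$${}^ux_i(g)=y_i(g),\qquad {}^uy_i(g)=x_i(g)y_i(g). \tag{2}$$

Conjugating (1) by $u$ shows that $y_i(g)$ commutes with $x_j(h)y_j(h)$. By (1) it then commutes with $y_j(h)$. Conjugating this by $u^{-1}$ shows that $x_i(g)$ commutes with $x_j(h)$. So the subgroup $A$ generated by all the $x_i(g)$ and $y_i(g)$ is abelian. It is normalized by $\pi\times\pi$, and ${}^uA=A$ by (2). Hence $E=A\cdot D(\pi)$.

The natural map $E\to\widehat M\rtimes D(\pi)$ is the identity on $D(\pi)$. It sends the given generating family of the abelian group $A$ to a $\mathbb Z$-basis of $\widehat M$. It is therefore an isomorphism.

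In general, write $M$ as the quotient of a free module $F$ of finite rank by finitely many relators $v$. Since $u\cdot(v,0)=(0,v)$, the group $\widehat M\rtimes D(\pi)$ is obtained from $\widehat F\rtimes D(\pi)$ by killing the finitely many elements $(v,0)$.

If $\pi$ has solvable word problem, then the diagonal of $\pi\times\pi$ is decidable, so $D(\pi)$ has solvable word problem by Britton's lemma. Any word can be rewritten effectively as an element of $\widehat M$ times an element of $D(\pi)$. This proves the last assertion. ∎

### A module that is a proper direct summand of itself

Let $B=\langle a,t\mid tat^{-1}=a^2\rangle$. For $\lambda\in k^\times$ put
$$M_\lambda=kB/kB(a-\lambda).$$
This is a finitely presented $\mathbb ZB$-module, induced from a one-dimensional $k\langle a\rangle$-module. It has a basis indexed by $B/\langle a\rangle$. Its word problem is solvable, since $B$ is the group of affine maps of $\mathbb Q$ generated by $a\colon z\mapsto z+1$ and $t\colon z\mapsto 2z$.

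**Lemma 3.2.** *We have $M_{\lambda^2}\cong M_\lambda\oplus M_{-\lambda}$. In particular,*
$$M_1\cong M_1\oplus M_{-1}\cong M_1\oplus M_2\oplus M_3 .$$

*Proof.* Right multiplication by $t^{-1}$ is an automorphism of the left module $kB$. It carries $kB(a-\lambda^2)$ onto $kB\,t(a-\lambda^2)t^{-1}=kB(a^2-\lambda^2)$. Hence
$$M_{\lambda^2}\cong kB\otimes_{k[a^{\pm1}]}k[a^{\pm1}]/(a^2-\lambda^2)\cong M_\lambda\oplus M_{-\lambda}$$
by the Chinese remainder theorem. Now take $\lambda=1$ and $\lambda=2$. ∎

*Proof of Theorem A.* The module $M_1$ has one generator $m$ and the relations $5m=0$ and $am=m$. The presentation of $\widehat{M_1}\rtimes D(B)$ produced by Lemma 3.1 is the one in the theorem, and its word problem is solvable. By Lemma 3.2, $\widehat{M_1}\cong\widehat{M_1}\oplus\widehat{M_{-1}}$, where $\widehat{M_{-1}}\ne0$. Apply Lemma 2.3 and Fact 2.1. ∎

The same module shows how far Ho's results on solvable groups can extend.

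**Corollary 3.3.** *There is a computable finitely generated solvable group of derived length $3$ with no d-$\Sigma_2$ Scott sentence. Every finitely generated metabelian group has a d-$\Sigma_2$ Scott sentence.*

*Proof.* The group $M_1\rtimes B$ is computable, has derived length at most $3$, and is self-reflective by Lemma 2.3. So it suffices to prove the second assertion.

A finitely generated metabelian group $G=\langle\bar g\rangle$ is Hopfian and is defined within the metabelian variety by finitely many relations $\theta$ [Ha]. Suppose $H=\langle\bar h\rangle\preceq_1G$ and $H\cong G$, and write $\bar h=\bar w(\bar g)$. A solution in $H$ of $\theta(\bar x)\wedge\bar w(\bar x)=\bar h$ defines a retraction $G\to H$. This is injective because $G$ is Hopfian, so $H=G$. Apply Fact 2.1. ∎

## 4. Controlling homomorphisms

For Theorems B and D we need to pass from group homomorphisms back to module homomorphisms.

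**Lemma 4.1.** *If $M'$ has no nonzero $\pi$-fixed vector, then every $D(\pi)$-homomorphism $F\colon\widehat M\to\widehat{M'}$ equals $f\oplus f$ for some $\pi$-homomorphism $f\colon M\to M'$.*

*Proof.* The vector $F(v,0)$ is fixed by $1\times\pi$, so it has the form $(f(v),0)$. The map $f$ is $\pi$-linear, and applying $u$ gives $F(0,v)=(0,f(v))$. ∎

**Lemma 4.2.** *Let $Q$ be a finitely presented group containing $\mathbb Z^2$. There is an epimorphism $\Gamma\to Q$ such that:*

1. *$\Gamma$ is torsion-free hyperbolic and $\operatorname{Out}(\Gamma)$ is finite;*
2. *if $N$ is a $Q$-module and $N\rtimes Q$ is finitely presented, then $N\rtimes\Gamma$ is finitely presented.*

*Proof.* Rips's construction [Ri] gives a torsion-free hyperbolic group $\Gamma$ and an epimorphism $\Gamma\to Q$ with finitely generated kernel $K$. Since $Q$ contains $\mathbb Z^2$, the group $\Gamma$ is non-elementary and $K\ne1$.

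(1) A hyperbolic group with infinite outer automorphism group splits nontrivially over a virtually cyclic subgroup [Pau, BF]. Suppose $\Gamma$ splits over such a subgroup $C$, and let $T$ be the Bass–Serre tree, on which $\Gamma$ acts minimally.

If $K$ fixes a vertex, then by normality it fixes all of $T$, so $K\le C$. But a non-elementary hyperbolic group has no infinite virtually cyclic normal subgroup. So the finitely generated group $K$ fixes no vertex, and it has a unique minimal invariant subtree, on which it acts cocompactly. By normality this subtree is $T$. Thus $KC$ has finite index in $\Gamma$, and $Q$ is virtually cyclic, a contradiction.

(2) Present $N\rtimes Q$ by adding to $Q$ finitely many generators from $N$ and finitely many relations. Add the same generators to $\Gamma$, together with lifts of these relations, and make the new generators commute with a finite generating set of $K$. In the resulting finitely presented group $E$, the image of $K$ is normal and the quotient by it is $N\rtimes Q$. The natural map $E\to N\rtimes\Gamma$ is the identity on $K$ and induces an isomorphism modulo $K$. So it is an isomorphism. ∎

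If $N$ is a $k$-vector space, then $N$ is exactly the set of torsion elements of $N\rtimes\Gamma$. Every homomorphism between two such groups therefore induces an endomorphism of $\Gamma$. Also, $N\rtimes\Gamma$ has solvable word problem whenever the finitely generated module $N$ does.

## 5. Proof of Theorem B

Fix a c.e. set $W$, which we may take to consist of positive integers. Let $C=\bigoplus_{n\ge1}\langle c_n\rangle$, where $c_n$ has order $5^s$ if $n$ enters $W$ at stage $s$, and infinite order if $n\notin W$. The word problem of $C$ is solvable: to test $c_n^m=1$ for $m\ne0$, run the enumeration for $|m|$ stages.

**Lemma 5.1.** *The set of units of $kC$ is computable from $W$, and $1+c_n$ is a unit if and only if $n\in W$.*

*Proof.* Setting $c_n=1$ for all $n\in W$ maps $kC$ onto the Laurent polynomial ring in the remaining $c_n$. The kernel is a nil ideal, since $kC$ is commutative and $(c_n-1)^{5^s}=0$ when $c_n$ has order $5^s$. So an element is a unit exactly when its image is a nonzero scalar multiple of a monomial. ∎

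**Lemma 5.2.** *There are a finitely presented group $\pi$ containing $C$ and $\mathbb Z$, and a finitely presented $k\pi$-module $M$, with the following properties.*

1. *Both $\pi$ and $M$ have solvable word problem, and a word for $c_n$ can be computed from $n$.*
2. *$M$ has no nonzero $\pi$-fixed vector.*
3. *$\operatorname{End}_\pi(M)=kC$, this ring acts computably, and $M$ is a nonzero free $kC$-module.*

*Proof.* We start from a construction of P. Hall [Ha]. Take the central extension of $\bigoplus_{i\in\mathbb Z}\mathbb Z$ by $C$ with generators $b_i$ and commutators $[b_i,b_{i+n}]=c_n$. Let $A$ be its semidirect product with $\langle\tau\rangle\cong\mathbb Z$, where ${}^\tau b_i=b_{i+1}$. Then $A=\langle b_0,\tau\rangle$, and $C$ is central in $A$. The normal form $c\cdot\prod_i b_i^{e_i}\cdot\tau^m$ solves the word problem and decides membership in $C$.

In the central product $(A\times A)/\{(c,c^{-1}):c\in C\}$, the images $A_1,A_2$ of the two factors satisfy $A_1\cap A_2=C$. This finitely generated group has solvable word problem, and membership in each $A_i$ is decidable.

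Every finitely generated group with solvable word problem embeds without distortion in a finitely presented group with solvable word problem [BORS, Theorem 1.1]. Let $A^*$ be such a group for the central product. Since the embedding is undistorted, membership in $A_1$ and $A_2$ is still decidable in $A^*$. Put
$$\pi=\langle A^*,y_1,y_2\mid [y_1,A_1]=[y_2,A_2]=1\rangle,\qquad H=\langle y_1,y_2\rangle,\qquad M=k[\pi/H].$$
The group $\pi$ is finitely presented, and it has solvable word problem by Britton's lemma. Killing $A^*$ defines a retraction $p$ of $\pi$ onto the free group $H$. Since $g\in H$ exactly when $g=p(g)$, the word problem of $M$ is solvable. The module $M$ is finitely presented because $H$ is finitely generated, and (2) holds because $H$ has infinite index.

The endomorphisms of $M$ correspond to its $H$-fixed vectors. These are spanned by the sums over the finite $H$-orbits in $\pi/H$. Identify $\pi/H$ with $\ker p$, so that $H$ acts by conjugation. Every element of $C$ is fixed.

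Conversely, let $g\in\ker p$ have a finite orbit. Then $g$ commutes with $y_1^n$ and $y_2^n$ for some $n\ge1$, so it preserves the axes of $y_1$ and $y_2$ in the Bass–Serre tree of $\pi$. Both axes pass through the base vertex, and their edges lie in different orbits, so they meet only there. Hence $g\in A^*$. Britton's lemma applied to $[g,y_i^n]=1$ now gives $g\in A_1\cap A_2=C$.

Thus $\operatorname{End}_\pi(M)=kC$, with $c$ acting by $gH\mapsto gcH$. This action of $C$ on $\pi/H$ is free because $C\cap H=1$, which proves (3). ∎

*Proof of Theorem B.* Apply Lemma 4.2 to $Q=D(\pi)$, and put
$$N=\widehat M,\qquad G_W=N\rtimes\Gamma,\qquad e=|\operatorname{Out}(\Gamma)|.$$
By Lemmas 3.1 and 4.2, $G_W$ is finitely presented. Its word problem is solvable.

An endomorphism $\varphi$ of $G_W$ induces an endomorphism $\bar\varphi$ of $\Gamma$, and $\bar\varphi$ is an automorphism if and only if $\bar\varphi^{\,e}$ is inner. Suppose $\bar\varphi^{\,e}$ is conjugation by $\gamma\in\Gamma$. Then $\psi(g)=\gamma^{-1}\varphi^e(g)\gamma$ induces the identity on $\Gamma$, so $\psi|_N$ is a module endomorphism. By Lemmas 4.1 and 5.2, it is multiplication by some $r\in kC$. Since $N$ is a nonzero free module over the commutative ring $kC$,
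$$\varphi\text{ is onto}\ \Rightarrow\ \psi|_N\text{ is onto}\ \Rightarrow\ r\text{ is a unit}\ \Rightarrow\ \psi\text{ is bijective}\ \Rightarrow\ \varphi\text{ is bijective}. \tag{3}$$
Torsion-free hyperbolic groups are Hopfian [Se]. So $\bar\varphi$ is an automorphism whenever $\varphi$ is onto, and (3) shows that $G_W$ is Hopfian.

Let $O$ be the orbit of a generating tuple $\bar g$. With oracle $W$ we decide whether $\bar h\in O$ as follows.

- Check that $\bar g\mapsto\bar h$ defines an endomorphism $\varphi$.
- Check that $\bar\varphi^{\,e}$ is inner, and find $\gamma$. This is possible because simultaneous conjugacy of finite tuples is decidable in hyperbolic groups [BH].
- Find $r$ from the value of $\psi$ on the vector $(H,0)\in N$, and check that $r$ is a unit using Lemma 5.1.

By (3), $\bar h\in O$ exactly when all three checks succeed. Thus $O\le_TW$.

Conversely, from $n$ we can compute the endomorphism that is the identity on $\Gamma$ and multiplication by $1+c_n$ on $N$. It is an automorphism exactly when $n\in W$. Hence $O\equiv_TW$, and Lemma 2.4 gives the assertion about Scott sentences.

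In particular, $G_W$ has a $W$-computable d-$\Sigma_2$ Scott sentence, so its index set is a difference of two $\Sigma^0_2(W)$ sets. If $W$ is low, then $\Sigma^0_2(W)=\Sigma^0_2$. ∎

## 6. Proof of Theorem C

We first construct a finitely presented ring isomorphic to its square, and then pass to Steinberg groups. A similar passage from rings to groups is used in [PT] in the finitely generated setting.

### A finitely presented ring isomorphic to its square

The following group is a block version of Abels's group. Variants of this kind were used by Cornulier [Co].

**Lemma 6.1.** *There is a finitely presented group $\Lambda$ with a central subgroup $C\cong\mathbb Z[\frac12]^2$ such that every element of $\mathrm{GL}_2(\mathbb Z[\frac12])$, acting on $C$, extends to an automorphism of $\Lambda$.*

*Proof.* Let $T$ be the group of upper triangular $3\times3$ matrices over $\mathbb Z[\frac12]$ with diagonal $(2^i,2^j,1)$, where $i,j\in\mathbb Z$. It acts by right multiplication on the row vectors $V=\mathbb Z[\frac12]^3$. Write $V=V_1\oplus V_2\oplus V_3$ with $V_i=\mathbb Z[\frac12]e_i$. The semidirect product $V\rtimes T$ is the group of upper triangular $4\times4$ matrices over $\mathbb Z[\frac12]$ with diagonal $(1,2^i,2^j,1)$. Abels proved that it is finitely presented [Ab].

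Let $V'$ be a second copy of $V$, and put $\Lambda=(V\oplus V')\rtimes T$. The subgroup $C=V_3\oplus V_3'$ is central. View $V\oplus V'$ as the group of $2\times3$ matrices. Left multiplication by $\mathrm{GL}_2(\mathbb Z[\frac12])$ commutes with the action of $T$, and gives the required automorphisms.

The amalgam $(V\rtimes T)*_T(V'\rtimes T)$ is finitely presented, since $T$ is finitely generated. The group $\Lambda$ is obtained from it by imposing $[V,V']=1$. We claim that the two relations
$$[e_1,e_1']=[e_2,e_1']=1$$
suffice. Conjugating them by the powers of $\operatorname{diag}(2,2,1)$ shows that $2^{-n}e_1$ and $2^{-n}e_2$ commute with $2^{-n}e_1'$ for all $n$. So $V_1$ and $V_2$ commute with $V_1'$. The matrix $I+E_{23}$ fixes $V'_1$ and sends $(0,z,0)$ to $(0,z,z)$, so $V_3$ also commutes with $V_1'$. Thus $[V,V_1']=1$. Since $V$ is $T$-invariant and the $T$-conjugates of $V_1'$ generate $V'$, we get $[V,V']=1$. ∎

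**Proposition 6.2.** *There is a nonzero finitely presented $k$-algebra $R_0$ with $R_0\cong R_0\times R_0$.*

*Proof.* Write $C$ multiplicatively. For a $\mathbb Z[\frac12]$-basis $(b,c)$ of $C$, put
$$R(b,c)=k\Lambda/(b-1,\ c+1).$$
This algebra is finitely presented. It is nonzero because $k\Lambda$ is a free module over the central subalgebra $k[b^{\pm1},c^{\pm1}]$. By Lemma 6.1, its isomorphism type $R_0$ does not depend on the basis.

Let $d\in C$ satisfy $d^2=b$. In $R(b,c)$ the element $d$ is central and $d^2=1$. So $R(b,c)$ is the product of its quotients by $d-1$ and by $d+1$. Given $c=-1$, the relation $d=-1$ is equivalent to $dc=1$. Therefore
$$R(b,c)\cong R(d,c)\times R(dc,c).$$
Both $(d,c)$ and $(dc,c)$ are bases of $C$, so both factors are isomorphic to $R_0$. ∎

### From rings to groups

For $n\ge3$, the Steinberg group $\mathrm{St}_n(R)$ has generators $x_{ij}(r)$, for $1\le i\neq j\le n$ and $r\in R$, and relations
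$$
\begin{gathered}
x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad [x_{ij}(r),x_{jl}(s)]=x_{il}(rs)\quad(i\ne l),\\
[x_{ij}(r),x_{lm}(s)]=1\quad(j\ne l,\ i\ne m).
\end{gathered}
$$
It acts on the columns $R^n$ through the elementary group $E_n(R)$. Krstić and McCool proved that $\mathrm{St}_n(R)$ is finitely presented whenever $R$ is a finitely presented ring and $n\ge4$ [KM, Theorem 3]. Put
$$G(R)=R^4\rtimes\mathrm{St}_4(R).$$

**Lemma 6.3.** *The natural maps $\mathrm{St}_4(R\times R')\to\mathrm{St}_4(R)\times\mathrm{St}_4(R')$ and $G(R\times R')\to G(R)\times G(R')$ are isomorphisms.*

*Proof.* The assignments $x_{ij}(r)\mapsto x_{ij}(r,0)$ and $x_{ij}(s)\mapsto x_{ij}(0,s)$ define homomorphisms into $\mathrm{St}_4(R\times R')$. By the relations, $x_{ij}(r,0)$ commutes with $x_{lm}(0,s)$ whenever $(l,m)\neq(j,i)$. It then also commutes with $x_{ji}(0,s)=[x_{jl}(0,s),x_{li}(0,1)]$. So the two images commute, and we obtain an inverse to the first map. The second assertion follows. ∎

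At this point $\mathrm{St}_4(R_0)$ is already a nontrivial finitely presented group isomorphic to its square. It also has property (T), as does $\mathrm{St}_n(R)$ for every finitely generated ring $R$ and every $n\ge3$ [EJ]. The full theorem needs one more lemma.

**Lemma 6.4.** *If $R$ is a finitely presented ring, then $G(R)$ is finitely presented.*

*Proof.* Let $S\ni1$ be a finite generating set of $R$. Form a finitely presented group $E$ from $\mathrm{St}_4(R)$ by adding generators $v_1,\dots,v_4$ and relations
$$[v_i,v_j]=1,\qquad [x_{ij}(1),v_j]=v_i,\qquad [x_{il}(s),v_j]=1\quad(l\ne j,\ s\in S).$$
The last relations extend to all $s\in R$, by additivity and the identity $x_{il}(rs)=[x_{im}(r),x_{ml}(s)]$ with $m\notin\{i,j,l\}$.

Put $w_{ij}(r)=[x_{ij}(r),v_j]$. This element commutes with $v_l$ for $l\ne j$. For distinct $i,j,l$, conjugate $v_l$ by both sides of $x_{ij}(r)x_{jl}(1)=x_{il}(r)x_{jl}(1)x_{ij}(r)$. The result is
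$$w_{ij}(r)v_jv_l=v_jw_{il}(r)v_l .$$
So $w_{ij}(r)=w_{il}(r)$. Call this element $w_i(r)$. It commutes with all of $v_1,\dots,v_4$.

If $m\ne i$, then $x_{lm}(s)$ commutes with $w_i(r)$, as we see by writing $w_i(r)=w_{ij}(r)$ with $j\notin\{i,l,m\}$. Writing $w_l(s)=[x_{lm}(s),v_m]$ with $m\notin\{i,l\}$, we conclude that all the elements $w_i(r)$ commute with each other.

Conjugating $v_j$ by $x_{ij}(r)x_{ij}(s)$ now gives $w_i(r+s)=w_i(r)w_i(s)$. For distinct $i,j,l$, conjugating $v_j$ by both sides of $x_{li}(s)x_{ij}(r)=x_{lj}(sr)x_{ij}(r)x_{li}(s)$ gives
$${}^{x_{li}(s)}w_i(r)=w_i(r)w_l(sr).$$
Hence $(r_1,\dots,r_4)\mapsto\prod_iw_i(r_i)$, together with the identity on $\mathrm{St}_4(R)$, defines a homomorphism $G(R)\to E$. It is inverse to the map $E\to G(R)$ that sends $v_i$ to the $i$th basis vector. ∎

*Proof of Theorem C.* Every finitely presented group embeds in a finitely presented acyclic group [BDM]. So we may assume that the given group $H$ is acyclic. Let $J=k\langle x,y\mid xy=1\rangle$. The one-sided shift operators show that $yx\neq1$ in $J$. Put
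$$R=R_0\otimes_kJ\otimes_kkH .$$
This ring is finitely presented, and $R\cong R\times R$. By Lemmas 6.3 and 6.4, $G=G(R)$ is finitely presented and $G\cong G\times G$.

As a left module, $R=Ryx\oplus P$ with $P=R(1-yx)\ne0$. Moreover $Ryx=Rx\cong R$. So $R^4\cong R^4\oplus P^4$ as $\mathrm{St}_4(R)$-modules. By Lemma 2.3 and Fact 2.1, $G$ has no d-$\Sigma_2$ Scott sentence.

It remains to embed $H$. Since $H$ is perfect, Whitehead's lemma shows that $h\mapsto\operatorname{diag}(h,1,1)$ embeds $H$ in $E_3(R)$. The image of $\mathrm{St}_3(R)$ in $\mathrm{St}_4(R)$ is a central extension of $E_3(R)$ [Mi, proof of Theorem 5.1]. This extension splits over $H$, because $H_1(H)=H_2(H)=0$. Thus $H$ embeds in $\mathrm{St}_4(R)\le G$. ∎

## 7. Proof of Theorem D

Return to the $kB$-modules of Section 3, and put $N_j=M_1\oplus M_2^{\,j}$ for $j\ge0$. By Lemma 3.2, $M_1\cong M_1\oplus(M_2\oplus M_3)^n$ for every $n$. Hence
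$$N_i\cong N_j\oplus\big(M_3^{\,j}\oplus M_2^{\,i}\big)\qquad\text{for all }i,j. \tag{4}$$

**Lemma 7.1.** *The modules $N_j$ are pairwise non-isomorphic.*

*Proof.* Let $\varphi\colon N_i\to N_j$ be an isomorphism. Let $m,m_1,\dots,m_i$ be the standard generators of $N_i$, with $m$ generating $M_1$. Write the $M_1$-components of $\varphi(m)$ and $\varphi(m_h)$ as $rm$ and $r_hm$, with $r,r_h\in kB$. Let $\bar r\in k[t^{\pm1}]$ be the image of $r$ under $a\mapsto1$.

Fix $\lambda\in\{2,3\}$. Choose elements $\zeta_n$, for $n\in\mathbb Z$, in the algebraic closure $\bar k$ with $\zeta_0=\lambda$ and $\zeta_{n+1}=\zeta_n^2$. Then $\zeta_n=1$ for $n\ge2$, and $\zeta_n$ has order $2^{2-n}$ for $n\le2$. Define a $B$-module $E=\bigoplus_{n\in\mathbb Z}\bar ke_n$ by
$$ae_n=\zeta_ne_n,\qquad t^{-1}e_n=e_{n+1}.$$
The space $\operatorname{Hom}_B(M_\mu,E)$ is the $\mu$-eigenspace of $a$. So
$$\operatorname{Hom}_B(N_j,E)=E_+\oplus F_j,\qquad E_+=\bigoplus_{n\ge2}\bar ke_n,\qquad \dim F_j=\varepsilon j,$$
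where $\varepsilon=1$ if $\lambda=2$ and $\varepsilon=0$ if $\lambda=3$.

Consider the linear bijection $\varphi^*\colon E_+\oplus F_j\to E_+\oplus F_i$. The homomorphism $\varphi^*(e_n)$ sends $m$ to $re_n$ and $m_h$ to $r_he_n$. For large $n$, the elements $r$ and $r_h$ act on $e_n$ through their images in $k[t^{\pm1}]$. Then $r_he_n$ lies both in $E_+$ and in the $2$-eigenspace, so it is zero. Thus $\varphi^*(e_n)=\bar re_n\in E_+$ for large $n$. In particular $\bar r\neq0$.

Let $d$ be the largest exponent of $t^{-1}$ in $\bar r$. For large $n$, the map $\varphi^*$ sends
$$\langle e_2,\dots,e_n\rangle\oplus F_j\quad\text{into}\quad\langle e_2,\dots,e_{n+d}\rangle\oplus F_i .$$
It also sends any vector with top index $n'>n$ to a vector with top index $n'+d$. Since $\varphi^*$ is bijective, the two displayed spaces have the same dimension. Hence $d=\varepsilon(j-i)$. The integer $d$ does not depend on $\lambda$, so this holds for both $\varepsilon=0$ and $\varepsilon=1$. Therefore $i=j$. ∎

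*Proof of Theorem D(1).* Apply Lemma 4.2 to $D(B)$ and put $G_j=\widehat{N_j}\rtimes\Gamma$. These groups are finitely presented and have solvable word problem. The module $N_j$ contains every finite power of $M_2\oplus M_3$. So by (4) and Lemma 2.3, each $G_j$ is isomorphic to an existentially closed retract of each $G_i$. A $\Sigma_2$ sentence true in an existentially closed subgroup is true in the whole group, so all the $G_j$ satisfy the same $\Sigma_2$ sentences.

The $N_j$ have no nonzero fixed vectors, being induced from a subgroup of infinite index. By Lemmas 4.1 and 7.1, the $\Gamma$-modules $\widehat{N_j}$ are pairwise non-isomorphic. An isomorphism $G_i\cong G_j$ identifies $\widehat{N_j}$ with the twist of $\widehat{N_i}$ by an automorphism of $\Gamma$. Inner automorphisms do not change the isomorphism type of a module. So each isomorphism class contains at most $|\operatorname{Out}(\Gamma)|$ of the groups $G_j$. ∎

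*Proof of Theorem D(2).* A finite CW complex is homotopy equivalent to a finite polyhedron of the same dimension, so we work with CW complexes.

*Construction.* For $V=k^r$, let $L_V$ be a wedge of $r$ Moore spaces $S^3\cup_5e^4$, so that $H_3(L_V)=V$. There is a standard exact sequence for pointed homotopy classes,
$$0\to\operatorname{Ext}(V,\pi_4L_{V'})\to[L_V,L_{V'}]\to\operatorname{Hom}(V,V')\to0,$$
and $\pi_4L_{V'}=V'\otimes\mathbb Z/2=0$. So pointed homotopy classes of maps between these spaces correspond bijectively to linear maps.

Given $\alpha\in\mathrm{GL}(V)$, choose a pointed cellular map $f\colon L_V\to L_V$ that induces it. Form the mapping torus
$$T_f=L_V\times[0,1]\,\big/\,(z,0)\sim(f(z),1).$$
The base point sweeps out a circle in $T_f$. Let $K$ be the presentation complex of $B$. For an edge loop $\gamma$ in $K$, let $Y(\alpha,\gamma)$ be the complex obtained by attaching $T_f$ to $K$ along this circle via $\gamma$.

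The homotopy type of $T_f$ relative to the circle depends only on the conjugacy class of $\alpha$. So the homotopy type of $Y(\alpha,\gamma)$ relative to $K$ depends only on that class and on the free homotopy class of $\gamma$.

Put $Y(\alpha)=Y(\alpha,a)$. This is a finite 5-complex with fundamental group $B$, and it retracts onto $K$. We may take $Y(\alpha\oplus\beta)=Y(\alpha)\cup_KY(\beta)$, which retracts onto $Y(\alpha)$. Define $Y_j=Y(1\oplus2I_j)$.

*Mutual domination.* Define $\alpha'$ on $V\oplus V$ by $\alpha'(v,w)=(\alpha w,v)$. It is induced by the self-map of $L_V\vee L_V$ that sends the first summand identically to the second, and the second to the first by $f$. The mapping torus of this map consists of two cylinders placed end to end, with their base intervals identified. In other words, it is $T_f$ with its base circle wrapped twice around a circle. Since $a^2$ is conjugate to $a$,
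$$Y(\alpha',a)=Y(\alpha,a^2)\simeq Y(\alpha,a)\quad\text{relative to }K .$$
When $V=k$ and $\alpha=\lambda^2$, the matrix $\alpha'$ is conjugate to $\lambda\oplus(-\lambda)$. Therefore $Y(1)\simeq Y(1\oplus(-1))\simeq Y(1\oplus2\oplus3)$ relative to $K$. By induction,
$$Y_0\simeq Y(1\oplus2I_j\oplus3I_j).$$
The right side retracts onto $Y_j$, and $Y_j$ retracts onto $Y_0$. So all the $Y_j$ dominate one another.

*Homotopy types.* In the universal cover of $Y(\alpha)$, every 3-cell $\sigma$ is a cycle. The boundaries of the 4-cells impose the relations $5\sigma=0$ and $a\sigma=\alpha(\sigma)$ on the standard generators. Thus $H_3(\widetilde{Y_j})\cong N_j$ as a $B$-module. A homotopy equivalence $Y_i\simeq Y_j$ identifies $N_j$ with the twist of $N_i$ by an automorphism of $B$.

Every automorphism of $B=\mathbb Z[\frac12]\rtimes\langle t\rangle$ acts on the commutator subgroup $\mathbb Z[\frac12]$ as multiplication by some $\pm2^n$. It sends $t$ into the coset $\mathbb Z[\frac12]t$, all of whose elements are conjugate to $t$ under $\mathbb Z[\frac12]$. So $|\operatorname{Out}(B)|\le2$. By Lemma 7.1, each homotopy type contains at most two of the $Y_j$. ∎

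We leave two questions open. Can the group in Theorem A be chosen solvable? Can a nontrivial finitely presented group $G\cong G\times G$ have solvable word problem?
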